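\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}

\begin{document}
\title[Mean Curvature Flow under Lower Ricci Bounds]{Mean Curvature Flow on Metric Measure Spaces with Lower Ricci Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the level set flow by mean curvature is well posed on every $\RCD(K,\infty)$ space. No dimension bound and no local compactness is needed. Each Lipschitz function $u$ is the initial value of exactly one solution $(S_tu)_{t\ge0}$, and we prove
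\begin{itemize}
\item the contraction estimate $\Lip(S_tu)\le e^{-Kt}\,\Lip(u)$ and the decrease of the perimeter of almost every level set;
\item the stability of the flow under measured Gromov-Hausdorff convergence, collapsed or not;
\item its agreement with viscosity solutions on Riemannian manifolds, where the avoidance principle for non-compact flows is obtained from a lower Ricci bound alone.
\end{itemize}
The flow is constructed by composing one-step coupling estimates for Brownian motion. This also shows that the thresholding scheme $T_h$ of Merriman-Bence-Osher converges, through all singularities, at the sharp dimension-free rate
\[
\big\|T_{t/n}^n\,u-S_tu\big\|_\infty\le 6\,e^{K^-t}\,\Lip(u)\,\sqrt{\tfrac tn\,\log (en)}.
\]
\end{abstract}

\maketitle

\section{Heat Flow and Motion by Mean Curvature}

We fix a number $K\in\R$ and an $\RCD(K,\infty)$ space $(X,d,m)$. Thus $(X,d)$ is a complete separable length space, $m$ is a Borel measure with full support which is finite on bounded sets, the Cheeger energy $\E(f)=\int\Gamma(f)\,dm$ is quadratic, and the entropy is $K$-convex on the $L^2$-Wasserstein space.

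We write $\Lip(X)$ for the space of (possibly unbounded) Lipschitz functions, $|Df|$ for the local Lipschitz constant, and $d_A$ for the distance from a set $A$, with $d_\emptyset=\infty$. Moreover, $\xi$ denotes a standard Gaussian variable, $\Phi$ its distribution function, $\varphi=\Phi'$ and $I=\varphi\circ\Phi^{-1}$. Finally, $K^-=\max\{-K,0\}$ and
\[
\sigma_t=\Big(2\int_0^te^{-2Kr}\,dr\Big)^{1/2},\qquad \theta_t=e^{Kt}\sigma_t .
\]
Note that $\sigma_t'/\sigma_t=\theta_t^{-2}$, and that both $\sigma_t$ and $\theta_t$ are asymptotic to $\sqrt{2t}$ as $t\to0$.

\subsection{Heat Kernels and their Couplings}

Let us collect the known results on the heat semigroup $P_t=e^{t\Delta}$ which will be used.

\begin{proposition}[\cite{AGS}, \cite{AGMR}]\label{heat}
The operators $P_t$ are given by a semigroup of Markov kernels $p_t(x,\cdot)$, defined for all $x\in X$, and the following holds.
\begin{itemize}
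\item For $t>0$ the measure $p_t(x,\cdot)$ is absolutely continuous and has finite second moment. It converges to $\delta_x$ in $W_2$ as $t\to0$.
\item For $t>0$ and bounded Borel $f$ the function $P_tf$ is Lipschitz.
\item Every $f$ in the domain of $\E$ with $\Gamma(f)\le L^2$ has an $L$-Lipschitz version.
\end{itemize}
\end{proposition}

The chain rule for $\Delta$ yields the usual interpolation formula. If $g\in L^2\cap L^\infty$ takes its values in a compact interval $J\ni0$ and $F=F(r,z)$ is smooth on $[s,t]\times J$, then $m$-a.e.
\begin{equation}\label{duhamel}
F(t,P_tg)-P_{t-s}F(s,P_sg)=\int_s^tP_{t-r}\Big[\partial_rF(r,P_rg)-\partial_z^2F(r,P_rg)\,\Gamma(P_rg)\Big]dr.
\end{equation}
The left-hand side is continuous on $X$. Hence a sign of the integrand gives an inequality at every point.

\begin{theorem}[\cite{Sav}, \cite{St1}]\label{coupling}
For all $x,y\in X$ and $t>0$ there is a coupling of $p_t(x,\cdot)$ and $p_t(y,\cdot)$ which is concentrated on pairs $(x',y')$ with $d(x',y')\le e^{-Kt}d(x,y)$.
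\end{theorem}

In particular, $\Lip(P_tf)\le e^{-Kt}\Lip(f)$. Sturm \cite{St1} observed that this one-step property is reproduced without loss when couplings are composed. By refining the time grid he obtained pairs of Brownian motions whose distance contracts along almost every path. See \cite{BHS} for variable curvature bounds.

\begin{proposition}[\cite{BL}; \cite{DM}, Prop.~3.1]\label{reverse}
For every $f\in L^2(X,m)$ with $0\le f\le1$ and every $t>0$
\[
\Gamma(P_tf)\le \theta_t^{-2}\,I(P_tf)^2\qquad m\text{-a.e.}
\]
\end{proposition}

Since $I$ is concave, the same bound holds with $\eta+(1-2\eta)P_tf$ in place of $P_tf$, for $0<\eta<\frac12$. By Proposition \ref{heat}, the function $\Phi^{-1}(\eta+(1-2\eta)P_tf)$ is therefore $\theta_t^{-1}$-Lipschitz. Letting $\eta\to0$ and using monotone convergence in $f$, we obtain for every Borel $f:X\to[0,1]$
\begin{equation}\label{philip}
P_tf(x)\ge\Phi\Big(\Phi^{-1}\big(P_tf(y)\big)-\frac{d(x,y)}{\theta_t}\Big)\qquad(\forall x,y\in X).
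\end{equation}

\begin{proposition}[\cite{GMS}, Thm.~7.7]\label{gms}
Let $\RCD(K,\infty)$ spaces $X_i$ converge to $X$ in the pointed measured Gromov sense, and let this convergence be realized by isometric embeddings into a common complete separable space. If $X_i\ni x_i\to x\in X$, then the heat kernel measures $p^i_t(x_i,\cdot)$ converge weakly to $p_t(x,\cdot)$ for each $t>0$.
\end{proposition}

\subsection{Level Set Flow and Thresholding}

On a Riemannian manifold, all level sets of a function $u_t$ move by mean curvature if
\begin{equation}\label{level}
\partial_tu=\Delta u-\frac{\Hess\, u(\nabla u,\nabla u)}{|\nabla u|^2}.
\end{equation}
Evans-Spruck \cite{ES} and Chen-Giga-Goto \cite{CGG} solved this equation on $\R^n$ in the viscosity sense, and Ilmanen \cite{Il} treated manifolds. Soner \cite{So} described the flow through differential inequalities for distance functions.

Uniqueness amounts to an \emph{avoidance principle}: two flows at positive distance never meet. Under a lower Ricci bound this is known if one of the flows is compact, see \cite{HW}. For two non-compact flows White \cite{Wh} proved it assuming a positive injectivity radius and bounds for the curvature tensor and all its derivatives.

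The \emph{thresholding scheme} of Merriman-Bence-Osher \cite{MBO} replaces a set $A$ by
\[
\Theta_hA=\big\{P_h1_A\ge\tfrac12\big\}
\]
and repeats this step.Its convergence to the level set flow is due to Evans \cite{Ev} and Barles-Georgelin \cite{BG} on $\R^n$; for closed weighted manifolds see Laux-Lelmi \cite{LL}. Ishii \cite{Is} found the optimal rate for smooth compact flows.

\subsection{The Problem on Non-Smooth Spaces}

These results rely on smooth test functions and on Taylor expansions. Neither is available on $X$, and neither behaves well along a sequence of manifolds with only a lower Ricci bound. This leaves two questions. Is mean curvature flow well posed on $\RCD$ spaces? Do the flows on manifolds with $\Ric\ge K$ converge whenever the manifolds do?

To our knowledge both have been open, also for Ricci limit spaces. The closest result concerns the stationary case: Mondino-Semola \cite{MS} proved Laplacian bounds for the distance from perimeter minimizers in non-collapsed $\RCD(K,N)$ spaces.

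We answer both questions affirmatively (Theorems \ref{main} and \ref{stable}). Two consequences appear to be new already in the smooth setting. One is the sharp convergence rate of thresholding for arbitrary Lipschitz data, even on $\R^n$. The other is White's theorem without bounded geometry (Corollary \ref{smoothcor}).

The method is that of \cite{St1}: find estimates for a single time step which are expressed by couplings, so that they can be composed without loss, and then refine the grid. We need two such estimates. Theorem \ref{coupling} compares two Brownian motions on $X$ and controls Lipschitz constants. The second one compares a Brownian motion on $X$ with a diffusion on the half-line. It identifies the limit, and it also replaces the compactness argument of \cite{St1} by a Cauchy estimate.

Iterated nonlinear averages were used in a similar spirit for harmonic maps in \cite{St2}. For the role of Wasserstein contraction in the harmonic map heat flow on $\RCD$ spaces see \cite{HZZ}.

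\section{Thresholding and Couplings}

\subsection{A Single Time Step}

We start with the Gaussian isoperimetric inequality for heat kernel measures. It is due to Bakry-Ledoux \cite{BL}; see \cite{AM} for the $\RCD$ setting. We include a proof, since we need it at every point and without restrictions on $K$ or $m(X)$.

\begin{lemma}\label{iso}
For every Borel set $A$, all $h>0$, $a\ge0$ and $x\in X$
\[
p_h\big(x,\{d_A\le a\}\big)\ge\Phi\Big(\Phi^{-1}\big(P_h1_A(x)\big)+\frac a{\sigma_h}\Big).
\]
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $A$ is bounded and non-empty. Put $b_t=a/\sigma_t$ and $H(t,v)=\Phi(\Phi^{-1}(v)+b_t)$. With $y=\Phi^{-1}(v)+b_t$ we have
\[
\partial_tH=-\varphi(y)\,\frac{b_t}{\theta_t^2},\qquad \partial_v^2H=-\varphi(y)\,\frac{b_t}{I(v)^2}.
\]
For $v_t=\eta+(1-2\eta)P_t1_A$, Proposition \ref{reverse} thus gives $\partial_tH-\partial_v^2H\cdot\Gamma(v_t)\le0$. We apply \eqref{duhamel} on $[t,t+h]$ and let $\eta\to0$. The result is
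\begin{equation}\label{iso1}
H\big(t+h,P_{t+h}1_A\big)\le P_h\big[H(t,P_t1_A)\big]\qquad(\forall t>0).
\end{equation}
Since $P_h1_A$ is continuous, the left-hand side tends to $H(h,P_h1_A)$ as $t\to0$. As $0\le H\le1$, it remains to show that $H(t,P_t1_A)\to0$ pointwise on $\{d_A>a\}$.

The function $g=(a+1-d_A)_+$ has bounded support, and $\Gamma(P_rg)\le e^{-2Kr}$. Formula \eqref{duhamel} with $F(r,z)=\exp(\lambda z+\lambda^2\sigma_r^2/2)$ yields
\[
P_te^{\lambda g}\le\exp\big(\lambda P_tg+\lambda^2\sigma_t^2/2\big).
\]
Since $g=a+1$ on $A$, optimization in $\lambda\ge0$ leads to
\[
P_t1_A\le\exp\Big(-\frac{(a+1-P_tg)^2}{2\sigma_t^2}\Big).
\]
If $d_A(x)>a$, then $a+1-P_tg(x)$ converges to $\min\{d_A(x),a+1\}>a$. Hence there is $a'>a$ with $P_t1_A(x)\le\Phi(-a'/\sigma_t)$ for small $t$. Therefore $H(t,P_t1_A(x))\le\Phi((a-a')/\sigma_t)\to0$.
\end{proof}

Our comparison process is the diffusion on $\R$ with generator $\partial_z^2-Kz\,\partial_z$. Started at $z$, it has at time $t$ the law of $e^{-Kt}z+\sigma_t\xi$. By symmetry its modulus is again a Markov process, with semigroup
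\[
R_t\psi(z)=\EE\,\psi\big(|e^{-Kt}z+\sigma_t\xi|\big).
\]
We let $R_t$ act on non-decreasing functions $\psi:[0,\infty]\to[0,\infty]$, with $R_t\psi(\infty)=\psi(\infty)$. This class is preserved, because the probability of $\{|z+\xi|\le a\}$ decreases in $z\ge0$. Of particular importance is
\[
Q_t(z)=\EE\,\big|e^{-Kt}z+\sigma_t\xi\big|,\qquad Q_t(\infty)=\infty .
\]
It satisfies $R_hQ_t=Q_{t+h}$.

\begin{lemma}\label{onestep}
Let $A$ be a Borel set and $A'\subset\Theta_hA$. Then for every non-decreasing $\psi:[0,\infty]\to[0,\infty]$
\[
P_h(\psi\circ d_A)\le(R_h\psi)\circ d_{A'}\qquad\text{on }X.
\]
\end{lemma}

\begin{proof}
For $A'=\emptyset$ there is nothing to prove. Otherwise fix $x$ and put $z=d_{A'}(x)$. Applying \eqref{philip} with $y\in A'$ gives
\[
\Phi^{-1}(P_h1_A(x))\ge-z/\theta_h=-e^{-Kh}z/\sigma_h .
\]
By Lemma \ref{iso}, for all $a\ge0$
\[
p_h\big(x,\{d_A\le a\}\big)\ge\Phi\Big(\frac{a-e^{-Kh}z}{\sigma_h}\Big)\ge\mathbb P\big(|e^{-Kh}z+\sigma_h\xi|\le a\big).
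\]
Thus a point $x'$ with law $p_h(x,\cdot)$ can be coupled with $\xi$ so that $d_A(x')\le|e^{-Kh}z+\sigma_h\xi|$ almost surely. Now apply $\psi$ and take expectations.
\end{proof}

Inequality \eqref{philip} and Lemma \ref{iso} were combined in the same way in \cite{BGL}, in order to derive Harnack inequalities.

Thresholding all level sets of a function at once means taking medians. Recall that $\lambda$ is a \emph{median} of $u$ under a probability measure if both $\{u\le\lambda\}$ and $\{u\ge\lambda\}$ have measure at least $\frac12$.

\begin{lemma}\label{median}
Each $u\in\Lip(X)$ has a unique median $T_hu(x)$ under $p_h(x,\cdot)$. The operator $T_h$ has the following properties.
\begin{itemize}
\item[\bf(i)] It preserves order and commutes with composition by monotone Lipschitz functions $\R\to\R$. In particular, it is a contraction for the uniform distance.
\item[\bf(ii)] For all $\lambda\in\R$ we have $\{T_hu\le\lambda\}=\Theta_h\{u\le\lambda\}$ as well as
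\[
\{T_hu<\lambda\}\subset\Theta_h\{u<\lambda\},\qquad\{T_hu>\lambda\}\subset\Theta_h\{u>\lambda\}.
\]
\item[\bf(iii)] $\Lip(T_hu)\le e^{-Kh}\,\Lip(u)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\lambda$ be a median and $\lambda'>\lambda$. Then $\{u<\lambda'\}$ contains a uniform neighborhood of $\{u\le\lambda\}$. By Lemma \ref{iso} its measure exceeds $\frac12$, so $\lambda'$ is not a median. This proves uniqueness. Hence $T_hu(x)$ is the smallest $\lambda$ with $p_h(x,\{u\le\lambda\})\ge\frac12$, and (i) and (ii) follow from the definitions.

Under the coupling of Theorem \ref{coupling} we have almost surely
\[
u(x')\le u(y')+e^{-Kh}\Lip(u)\,d(x,y).
\]
Taking medians yields (iii).
\end{proof}

\subsection{Composition of Time Steps}

A \emph{partition} of $[0,t]$ is a set $\pi=\{0=t_0<\dots<t_n=t\}$. We put $h_j=t_j-t_{j-1}$, $|\pi|=\max_jh_j$ and
\[
T_\pi=T_{h_n}\circ\dots\circ T_{h_1}.
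\]

\begin{proposition}\label{compose}
Let $A_0,\dots,A_n$ be Borel sets with $A_j\subset\Theta_{h_j}A_{j-1}$ for all $j$. Then
\[
P_{t_j-t_i}\,d_{A_i}\le Q_{t_j-t_i}(d_{A_j})\qquad(\forall i\le j).
\]
\end{proposition}

\begin{proof}
For $j=i$ we have equality. If the claim holds for $j-1$, then Lemma \ref{onestep} with $\psi=Q_{t_{j-1}-t_i}$ gives
\[
P_{t_j-t_i}\,d_{A_i}\le P_{h_j}\big(\psi\circ d_{A_{j-1}}\big)\le(R_{h_j}\psi)\circ d_{A_j}=Q_{t_j-t_i}(d_{A_j}).\qedhere
\]
\end{proof}

The estimate involves neither the number nor the size of the steps between $t_i$ and $t_j$. We can therefore take it as the definition of the flow.

\section{Mean Curvature Flow on $X$}

\subsection{Weak Flows and the Avoidance Principle}

\begin{definition}\label{defflow}
Let $J\subset[0,\infty)$. A family $(A_t)_{t\in J}$ of subsets of $X$ is called a \emph{weak flow} if for all $s<t$ in $J$
\begin{equation}\label{weak}
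P_{t-s}\,d_{A_s}\le Q_{t-s}(d_{A_t})\qquad\text{on }X.
\end{equation}
A family $(u_t)_{t\in J}$ of real functions on $X$ is called a \emph{level set flow} if for every $\lambda\in\R$ both $(\{u_t<\lambda\})_{t\in J}$ and $(\{u_t>\lambda\})_{t\in J}$ are weak flows.
\end{definition}

For fixed $z>0$ we have $Q_h(z)=e^{-Kh}z+o(h)$. Thus \eqref{weak} is an integrated form of
\[
(\partial_t-\Delta)\,d_{A_t}\ge K\,d_{A_t}\qquad\text{on }\{d_{A_t}>0\}.
\]
This is the distance formulation of mean curvature flow \cite{So} and the parabolic analogue of the Laplacian bounds in \cite{MS}. Chapter 4 will show that on manifolds all classical flows and all viscosity flows satisfy \eqref{weak}.

Note that a weak flow which is empty at some time stays empty, and that unions of weak flows are weak flows. By Lemma \ref{median}(ii) and Proposition \ref{compose}, the functions $T_{h_j}\circ\dots\circ T_{h_1}u$ form a level set flow indexed by $\pi$.

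For $0<h\le t$ put
\[
\omega(t,h)=6\,e^{K^-t}\sqrt{h\,\log(et/h)}.
\]

\begin{lemma}\label{discrete}
Let $\pi$ be a partition of $[0,t]$, and let $(A_s)_{s\in\pi}$ and $(B_s)_{s\in\pi}$ be weak flows. Then
\[
d(A_0,B_0)\le e^{-Kt}\,d(A_t,B_t)+\omega(t,|\pi|).
\]
\end{lemma}

\begin{proof}
We may assume that $A_t$ and $B_t$, and hence all the earlier sets, are non-empty. Put
\[
D_j=e^{-Kt_j}d(A_{t_j},B_{t_j}),\qquad\tau_j^2=e^{-2Kt_{j-1}}\sigma_{h_j}^2=2\int_{t_{j-1}}^{t_j}e^{-2Ks}\,ds .
\]
Since $X$ is a length space, for each $\eta>0$ there is a point $x$ whose distances from $A_{t_j}$ and from $B_{t_j}$ are both at most $e^{Kt_j}(D_j/2+\eta)$. On the other hand,
\[
d_{A_{t_{j-1}}}+d_{B_{t_{j-1}}}\ge e^{Kt_{j-1}}D_{j-1}\qquad\text{on }X.
\]
We integrate this against $p_{h_j}(x,\cdot)$, use \eqref{weak} for both flows and let $\eta\to0$. This gives
\begin{equation}\label{recursion}
D_{j-1}\le2\,\EE\,\big|D_j/2+\tau_j\xi\big|.
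\end{equation}

For $z\ge0$ and $\tau>0$ we have
\[
\EE|z+\tau\xi|=z+2\,\EE(\tau\xi-z)_+\le z+2\tau\varphi(z/\tau)\le z+\tau e^{-z^2/2\tau^2}.
\]
The left-hand side increases in $z$. Hence \eqref{recursion} implies for every $r>0$
\[
D_{j-1}\le\max\{D_j,2r\}+2\tau_j\,e^{-r^2/2\tau_j^2},
\]
and by induction
\begin{equation}\label{sum}
D_0\le\max\{D_n,2r\}+2\sum_{j=1}^n\tau_j\,e^{-r^2/2\tau_j^2}.
\end{equation}

Now let $h=|\pi|$, $\tau=e^{K^-t}\sqrt{2h}$, $\Lambda=\log(et/h)\ge1$ and $r=\tau\sqrt{2\Lambda}$. Then $\tau_j\le\tau\le r$ and $\sum_j\tau_j^2\le\tau^2t/h$. The function $y\mapsto y^{-1}e^{-r^2/2y^2}$ increases on $(0,r]$. Therefore
\[
\sum_j\tau_j\,e^{-r^2/2\tau_j^2}\le\frac{\tau^2t}h\cdot\frac{e^{-\Lambda}}\tau=\frac\tau e .
\]
Thus $D_0-D_n\le(2\sqrt2+2/e)\,\tau\sqrt\Lambda\le4\tau\sqrt\Lambda\le\omega(t,h)$.
\end{proof}

Shifting the initial time and letting $|\pi|\to0$, we obtain the avoidance principle.

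\begin{theorem}\label{avoid}
If $(A_t)$ and $(B_t)$ are weak flows indexed by an interval, then $t\mapsto e^{-Kt}\,d(A_t,B_t)$ is non-decreasing.
\end{theorem}

\begin{corollary}\label{compare}
Let $\pi$ be a partition of $[0,t]$. Let $(u_s)_{s\in\pi}$ and $(v_s)_{s\in\pi}$ be level set flows with $u_0=v_0=u\in\Lip(X)$. Then
\[
\|u_t-v_t\|_\infty\le\Lip(u)\,\omega(t,|\pi|).
\]
\end{corollary}

\begin{proof}
Suppose that $u_t(x)<\lambda<\mu<v_t(x)$. The weak flows $A_s=\{u_s<\lambda\}$ and $B_s=\{v_s>\mu\}$ meet at time $t$. By Lemma \ref{discrete}, the sets $A_0$ and $B_0$ are non-empty and have distance at most $\omega(t,|\pi|)$. Hence $\mu-\lambda\le\Lip(u)\,\omega(t,|\pi|)$. The same argument applies with the two flows interchanged.
\end{proof}

\subsection{Existence, Uniqueness, and Rate of Convergence}

\begin{theorem}\label{main}
Let $(X,d,m)$ be an $\RCD(K,\infty)$ space and $u\in\Lip(X)$.
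\begin{itemize}
\item[\bf(i)] There is exactly one level set flow $(S_tu)_{t\ge0}$ with $S_0u=u$.
\item[\bf(ii)] For every partition $\pi$ of $[0,t]$ with mesh $h$
\[
\|T_\pi u-S_tu\|_\infty\le6\,e^{K^-t}\,\Lip(u)\,\sqrt{h\,\log(et/h)}.
\]
\item[\bf(iii)] The operators $S_t$ form a semigroup on $\Lip(X)$. They preserve order, they commute with composition by monotone Lipschitz functions, and
\[
\Lip(S_tu)\le e^{-Kt}\,\Lip(u).
\]
\item[\bf(iv)] We have $\|S_tu-P_tu\|_\infty\le\sigma_t\,\Lip(u)$, and $(t,x)\mapsto S_tu(x)$ is continuous.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\pi\subset\pi'$ be two partitions of $[0,t]$. The iterates along $\pi'$, restricted to the times in $\pi$, form a level set flow indexed by $\pi$. So do the iterates along $\pi$. By Corollary \ref{compare}
\begin{equation}\label{cauchy}
\|T_\pi u-T_{\pi'}u\|_\infty\le\Lip(u)\,\omega(t,|\pi|).
\end{equation}
Any two partitions have a common refinement. Hence the uniform limit
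\[
S_tu=\lim_{|\pi|\to0}T_\pi u
\]
exists, and (ii) follows from \eqref{cauchy}.

Properties (i) and (iii) of Lemma \ref{median} pass to the limit. Concatenating partitions and using that each $T_\pi$ is a contraction for the uniform distance, we obtain $S_{s+t}=S_t\circ S_s$. This proves (iii).

Next we show that $(S_tu)_{t\ge0}$ is a level set flow. By the semigroup property and since $S_t(-u)=-S_tu$, it suffices to check \eqref{weak} for sublevel sets and $s=0$. Given $\varepsilon>0$, we have $\{S_tu<\lambda-\varepsilon\}\subset\{T_\pi u<\lambda\}$ for sufficiently fine $\pi$. Thus
\[
P_t\,d_{\{u<\lambda\}}\le Q_t\big(d_{\{T_\pi u<\lambda\}}\big)\le Q_t\big(d_{\{S_tu<\lambda-\varepsilon\}}\big).
\]
As $\varepsilon\to0$ the last distance decreases to $d_{\{S_tu<\lambda\}}$. This proves existence. Uniqueness follows from Corollary \ref{compare} with $|\pi|\to0$.

Finally, let $\lambda>S_tu(x)$ and $A=\{u<\lambda\}$. Then \eqref{weak} gives $P_td_A(x)\le Q_t(0)\le\sigma_t$. Since $u\le\lambda+\Lip(u)\,d_A$, we get $P_tu(x)\le\lambda+\sigma_t\Lip(u)$. Together with the same bound for $-u$ this is the estimate in (iv). Applied to $S_tu$ it yields
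\[
|S_{t+h}u(x)-S_tu(x)|\le e^{-Kt}\,\Lip(u)\Big(\sigma_h+\int d(x,y)\,p_h(x,dy)\Big).
\]
The bracket tends to $0$ with $h$. In view of (iii) this proves joint continuity.
\end{proof}

The operators $T_h$ do not involve $K$. Hence $S_t$ depends only on $(X,d,m)$, and not on the curvature bound chosen in Definition \ref{defflow}.

\begin{example}
The order of convergence in (ii) cannot be improved, not even on $X=\R$ with $K=0$. Here every constant family of sets is a weak flow, because $d_A(x+\sigma_t\xi)\le|x-y+\sigma_t\xi|$ for all $y\in A$. Thus $S_t$ is the identity.

Take $u(x)=|x|$, $t=1$, $h=1/n$ and $\sigma=\sqrt{2h}$. The set $\Theta_h[-a,a]$ is either empty or an interval $[-a',a']$ with
\[
\Phi\Big(\frac{a-a'}\sigma\Big)-\frac12\ge\Phi\Big(-\frac{a+a'}\sigma\Big).
\]
In the latter case $a'<a$, and since $\varphi\le1$ we get $a-a'\ge\sigma\,\Phi(-2a/\sigma)$.

Now start with $a=\frac\sigma2\sqrt{\log n}$. Each step reduces the radius by at least $\sigma\,\Phi(-\sqrt{\log n})$, and for large $n$ this exceeds $a/n$. Hence $\{T_h^nu\le a\}=\emptyset$ by Lemma \ref{median}(ii). In particular,
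\[
T_h^nu(0)-S_1u(0)>\sqrt{\tfrac12\,h\log(1/h)}.
\]
\end{example}

\subsection{Decrease of the Perimeter}

So far the perimeter has played no role. We now show that it decreases along the flow. As usual (cf.\ \cite{ADG}), $\Per(E)$ is the infimum of $\liminf_k\int|Df_k|\,dm$ over all sequences of Lipschitz functions $f_k$ which converge to $1_E$ in $L^1$ on each ball.

\begin{theorem}\label{perimeter}
Let $u\in\Lip(X)$, $t>0$ and $\lambda\in\R$ be such that $m(\{u>\lambda\})<\infty$ and $m(\{S_tu=\lambda\})=0$. Then
\[
\Per(\{S_tu>\lambda\})\le\Per(\{u>\lambda\}).
\]
\end{theorem}

For given $t$, the second assumption excludes at most countably many $\lambda$.

\begin{proof}
For the indicator function $\chi$ of a set of finite measure we consider the heat content
\[
\mathcal H_h(\chi)=\int(1-\chi)\,P_h\chi\,dm=\frac12\,\|\chi-P_h\chi\|_1=\int P_{h/2}\chi\,(1-P_{h/2}\chi)\,dm .
\]
The identities follow from symmetry and conservation of mass. Let $h=t/n$, and let $\chi_j$ be the indicator function of $\{T_h^ju>\lambda\}$.

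\smallskip
{\bf i)} We first use the observation of Esedo\=glu-Otto \cite{EO} that thresholding decreases $\mathcal H_h$. We have $P_h\chi_j\ge\frac12$ where $\chi_{j+1}=1$, and $P_h\chi_j\le\frac12$ elsewhere. In particular, all the $\chi_j$ are integrable. With $\delta=\chi_{j+1}-\chi_j$,
\[
\mathcal H_h(\chi_{j+1})-\mathcal H_h(\chi_j)=\int\delta\,(1-2P_h\chi_j)\,dm-\|P_{h/2}\delta\|_2^2\le0 .
\]

{\bf ii)} Next we bound $\mathcal H_h(\chi_0)$ from above, following \cite{Le} and \cite{DM}. If $|g|\le1$, then \eqref{philip} applied to $(1+g)/2$ gives $\Lip(P_rg)\le\sqrt{2/\pi}\,\theta_r^{-1}$. For Lipschitz $f$ with bounded support and such $g\in L^2$ we have $\int g\,(f-P_hf)\,dm=\int_0^h\E(f,P_rg)\,dr$. Hence
\[
\|f-P_hf\|_1\le\sqrt{\frac2\pi}\,\int_0^h\frac{dr}{\theta_r}\cdot\int|Df|\,dm .
\]
We apply this to $\zeta f_k$. Here $0\le f_k\le1$ approximates $\chi_0$ as in the definition of the perimeter, and $\zeta=(1-d_{B})_+$ for a large ball $B$. In the limit $k\to\infty$ the cutoff adds at most $m(\{u>\lambda\}\setminus B)$ to the last integral. Letting $B$ exhaust $X$ we obtain
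\[
\mathcal H_h(\chi_0)\le(1+o(1))\,\sqrt{h/\pi}\;\Per(\{u>\lambda\})\qquad(h\to0).
\]

{\bf iii)} The lower bound is an argument of Modica-Mortola type. Put $v_n=P_{h/2}\chi_n$ and
\[
g_n=G\big(\Phi^{-1}(v_n)\big),\qquad G(z)=\sqrt\pi\int_{-\infty}^z\Phi(y)\,(1-\Phi(y))\,dy .
\]
Note that $G(-\infty)=0$ and $G(\infty)=1$. By \eqref{philip}, either $v_n$ is constant or $\Phi^{-1}(v_n)$ is finite and $\theta_{h/2}^{-1}$-Lipschitz. In both cases $g_n$ is Lipschitz with
\[
\int|Dg_n|\,dm\le\frac{\sqrt\pi}{\theta_{h/2}}\int v_n(1-v_n)\,dm=(1+o(1))\,\sqrt{\pi/h}\;\mathcal H_h(\chi_n).
\]
If $S_tu(x)\ne\lambda$, then by Theorem \ref{main} there is a ball around $x$ on which $\chi_n$ equals the constant $1_{\{S_tu>\lambda\}}(x)$ for all large $n$. Thus $v_n$ and $g_n$ converge to $1_{\{S_tu>\lambda\}}$ almost everywhere, and hence in $L^1$ on balls. Combining the three steps proves the claim.
\end{proof}

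\subsection{Stability under Convergence}

Let $\RCD(K,\infty)$ spaces $X_i$ converge to $X$ as in Proposition \ref{gms}. This covers pointed measured Gromov-Hausdorff convergence \cite{GMS}. We say that functions $u_i:X_i\to\R$ \emph{converge} to $u:X\to\R$ if $u_i(x_i)\to u(x)$ whenever $X_i\ni x_i\to x\in X$. An upper index $i$ refers to the operators on $X_i$.

\begin{theorem}\label{stable}
If $u_i\to u$ and $\sup_i\Lip(u_i)<\infty$, then $S^i_tu_i\to S_tu$ for every $t\ge0$.
\end{theorem}

\begin{proof}
Let $h>0$ and $x_i\to x$. By Proposition \ref{gms} and Skorokhod's representation theorem, the law of $u_i$ under $p^i_h(x_i,\cdot)$ converges weakly to the law of $u$ under $p_h(x,\cdot)$. The latter has a unique median, so the medians converge. That is, $T^i_hu_i\to T_hu$.

By Lemma \ref{median}(iii) this argument can be iterated, which gives $(T^i_{t/n})^nu_i\to T_{t/n}^nu$ for each fixed $n$. The error in Theorem \ref{main}(ii) tends to $0$ as $n\to\infty$, uniformly in $i$. The claim follows.
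\end{proof}

\section{Riemannian Manifolds}

In this chapter $X=M$ is a complete connected Riemannian manifold with $\Ric\ge K$, and $m$ is its volume measure. Nothing is assumed about the injectivity radius or the full curvature tensor.

\subsection{From Viscosity Flows to Weak Flows}

A closed set $Z\subset[0,\infty)\times M$ will be called a \emph{viscosity flow} if $1_Z$ is a viscosity subsolution of \eqref{level}. Explicitly: whenever $\psi$ is smooth near $(t_0,y_0)\in Z$, $t_0>0$, and $\psi|_Z$ has a local maximum at this point, there is a unit vector $e$ with $\nabla\psi\in\R e$ such that
\begin{equation}\label{visc}
\partial_t\psi\ge\Delta\psi-\Hess\,\psi(e,e)\qquad\text{at }(t_0,y_0).
\end{equation}
The space-time track of a smooth mean curvature flow of hypersurfaces, properly immersed in space-time, has this property, with $e$ the unit normal. So do the sets $\{v\le\lambda\}$ and $\{v\ge\lambda\}$ for every continuous viscosity solution $v$ of \eqref{level}. This is the well-known invariance of the equation under relabeling of the levels, see \cite{Il}, \cite{Gi}.

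\begin{theorem}\label{smooth}
The time slices $(Z_t)_{t\ge0}$ of a viscosity flow form a weak flow.
\end{theorem}

\begin{proof}
We double the variables as in \cite{Il}, coupling by parallel transport in the directions orthogonal to a shortest geodesic.

After a time shift it suffices to prove \eqref{weak} for the times $0$ and $T$. Write $Q(t,z)=Q_t(z)$ for $z\in\R$. This function is continuous and even in $z$, with $Q(0,z)=|z|$ and $Q(t,z)\ge e^{-Kt}|z|$. For $t>0$ it is smooth, $\partial_zQ>0$ for $z>0$, and
\begin{equation}\label{ou}
\partial_tQ=\partial_z^2Q-Kz\,\partial_zQ .
\end{equation}

Fix $o\in M$ and $R,\varepsilon>0$. Put $f_t=P_t\big(\min\{d_{Z_0},R\}-\varepsilon\,d(o,\cdot)\big)$ and
\[
\Psi(t,x,y)=f_t(x)-Q\big(t,d(x,y)\big)-\frac\varepsilon{T+1-t}
\]
for $0\le t<T+1$, $x\in M$ and $y\in Z_t$. We claim that $\Psi\le0$. Taking $t=T$ and letting $\varepsilon\to0$ and then $R\to\infty$, this will give \eqref{weak}.

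By Laplacian comparison, $\int d(x,x')\,p_t(x,dx')$ is bounded uniformly in $x\in M$ and $t\le T+1$. Hence $f_t(x)\le C-\varepsilon\,d(o,x)$, and the set $\{\Psi\ge0\}$ is compact. If the claim fails, then $\Psi$ attains a positive maximum at some $(t_0,x_0,y_0)$. Here $t_0>0$, since $f_0(x)\le d(x,y)$ for $y\in Z_0$.

Put $z=d(x_0,y_0)$ and $f=f_{t_0}$, and evaluate derivatives of $Q$ at $(t_0,z)$. Let $\gamma:\R\to M$ be any unit speed geodesic with $\gamma(0)=y_0$ and $\gamma(z)=x_0$. Since $d(\gamma(a),y_0)\le|a|$, the function $a\mapsto f(\gamma(a))-Q(t_0,a)$ is maximal at $a=z$. Therefore
\begin{equation}\label{upper}
\Hess f\big(\dot\gamma(z),\dot\gamma(z)\big)\le\partial_z^2Q .
\end{equation}
We will contradict this inequality.

\smallskip
{\bf i)} Assume $z=0$. We apply \eqref{visc} to
\[
\psi(t,y)=f_t(y)-Q(t,0)-\frac{\varepsilon}{T+1-t}.
\]
As $\partial_tf_t=\Delta f_t$, we obtain a unit vector $e$ with $\Hess f(e,e)>\partial_tQ=\partial_z^2Q$. This contradicts \eqref{upper} for the geodesic with $\dot\gamma(0)=e$.

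\smallskip
{\bf ii)} Assume $z>0$. For small $a>0$ the function $z-a+d(\gamma(z-a),\cdot)$ is smooth near $x_0$ and touches $d(y_0,\cdot)$ from above there. Hence maximality gives $\nabla f(x_0)=\partial_zQ\cdot\dot\gamma(z)$.

For $y=\exp_{y_0}(w)$ near $y_0$ let $W$ be the parallel field along $\gamma$ with $W(0)=w$. Let $\ell(y)$ be the length and $F(y)$ the endpoint of the curve $a\mapsto\exp_{\gamma(a)}W(a)$, $a\in[0,z]$. Then $\ell(y)\ge d(F(y),y)$, with equality at $y_0$. By the first and second variation formulas, at $y_0$
\[
\nabla\ell=0,\qquad\sum_i\Hess\,\ell(w_i,w_i)=-\int_0^z\Ric(\dot\gamma,\dot\gamma)\,da\le-Kz,
\]
where $(w_i)$ is an orthonormal basis of $\dot\gamma(0)^\perp$.

The restriction to $Z$ of the smooth function
\[
\psi(t,y)=f_t(F(y))-Q(t,\ell(y))-\frac\varepsilon{T+1-t}
\]
has a local maximum at $(t_0,y_0)$. Its gradient there is $\partial_zQ\cdot\dot\gamma(0)\ne0$. Thus \eqref{visc} holds with $e=\dot\gamma(0)$ and yields
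\[
\Delta f(x_0)-\partial_tQ>\Delta f(x_0)-\Hess f\big(\dot\gamma(z),\dot\gamma(z)\big)+Kz\,\partial_zQ .
\]
By \eqref{ou} this contradicts \eqref{upper}.
\end{proof}

\subsection{Avoidance and Uniqueness without Bounded Geometry}

\begin{corollary}\label{smoothcor}
Let $M$ be a complete connected Riemannian manifold with $\Ric\ge K$.
\begin{itemize}
\item[\bf(i)] For any two viscosity flows $Y$ and $Z$, compact or not, the function $t\mapsto e^{-Kt}d(Y_t,Z_t)$ is non-decreasing.
\item[\bf(ii)] Every continuous viscosity solution $v$ of \eqref{level} with $v_0\in\Lip(M)$ is given by $v_t=S_tv_0$. No growth condition on $v$ is needed.
\end{itemize}
\end{corollary}

\begin{proof}
Assertion (i) follows from Theorems \ref{smooth} and \ref{avoid}. In (ii), the family $\{v_t<\lambda\}$ is the union of the weak flows $\{v_t\le\lambda-1/k\}$, $k\in\mathbb N$, and similarly for superlevel sets. Thus $(v_t)$ is a level set flow, and Theorem \ref{main}(i) applies.
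\end{proof}

\begin{remark}
In particular, $S_t$ is the flow of \cite{ES}, \cite{CGG} on $\R^n$ and the flow of \cite{Il} on closed manifolds. Theorem \ref{main}(ii) is therefore an error estimate for the classical thresholding scheme. Theorem \ref{stable} shows that the classical flows on closed manifolds with $\Ric\ge K$ converge along every measured Gromov-Hausdorff convergent sequence, and that the limit flow depends only on the limit space and the limit of the initial data.
\end{remark}

\end{document}
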